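\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Lop}{\mathcal{L}}
\newcommand{\Sol}{\mathcal{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{main-theorem}{Main Theorem}
\numberwithin{equation}{section}

\title[Uniqueness of solitary capillary-gravity waves]{On the uniqueness of solitary capillary-gravity water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the subcritical solitary waves of the two-dimensional irrotational Euler equations in finite depth when the Bond number satisfies $T\ge\frac4{\pi^2}$. Each Froude number in $(0,1)$ carries at most one solitary wave, and exactly one if $T\ge\frac12$. Nothing is assumed about amplitude, sign, symmetry or rate of decay, and the surface is allowed to overhang. The wave is shown to be a symmetric, monotone and nondegenerate wave of depression, with Morse index one. The threshold is sharp: for every $T$ slightly below $\frac4{\pi^2}$, infinitely many solitary waves share one speed. The proofs rest on a comparison principle for the logarithm of the surface speed, which holds at all amplitudes in spite of the curvature term. Its threshold is the one found by Ehrnstr\"om, Johnson, Maehlen and Remonato for the kernel of the capillary-gravity Whitham equation.
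\end{abstract}

\maketitle

\section{Introduction}

This paper concerns solitary waves on a layer of irrotational ideal fluid, under gravity and surface tension. We move with the wave, and take the undisturbed depth and the wave speed as units. The fluid then fills the region $\Omega$ between the bed $y=0$ and a surface $S$, and the stream function satisfies
\begin{equation}\label{e:euler}
\begin{gathered}
\Delta\psi=0\ \text{ in }\Omega,\qquad \psi=0\ \text{ on }y=0,\qquad \psi=1\ \text{ on }S,\\
\tfrac{c^2}{2}\bigl(|\nabla\psi|^2-1\bigr)+y-1=T\kappa\ \text{ on }S.
\end{gathered}
\end{equation}
Here $c>0$ is the Froude number, $T>0$ is the Bond number, and $\kappa$ is the curvature, counted positive at a trough. \emph{A solitary wave is a non-flat solution for which $S$ is a smooth simple curve in $y>0$, is a graph asymptotic to $y=1$ for large $|x|$, and $\nabla\psi\to(0,1)$ uniformly as $|x|\to\infty$.} Linear waves travel with the speeds
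\[
m_T(\xi)=\Bigl(\frac{(1+T\xi^2)\tanh\xi}{\xi}\Bigr)^{1/2}.
\]
For $T\ge\frac13$ these fill $[1,\infty)$, so the non-resonant speeds are the subcritical ones, $c<1$.

Without surface tension, every solitary wave is a symmetric and monotone wave of elevation, by the theorems of Craig and Sternberg \cite{CS} and of Kozlov, Lokharu and Wheeler \cite{KLW}. The curvature term obstructs the maximum principles behind such results. For $T>\frac13$, small waves of depression are well understood \cite{AK,Ki,Mi,Bu}, and large ones have been computed by Hunter and Vanden-Broeck \cite{HV}. Uniqueness fails near $(T,c)=(\frac13,1)$, where Buffoni, Groves and Toland found infinitely many multi-troughed waves \cite{BGT}; see \cite{CDD} for computations. The global bifurcation theorems for periodic waves \cite{ASW,WW} leave several alternatives open and do not control the shape of the waves. We know of no earlier symmetry or uniqueness theorem for \eqref{e:euler} at unrestricted amplitude.

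This lack of control led Ehrnstr\"om, Johnson, Maehlen and Remonato \cite{EJMR} to study the Whitham model with symbol $m_T$. They proved that the convolution kernel with symbol $1/m_T$ is completely monotone exactly when
\[
T\ge T_*:=\tfrac4{\pi^2},
\]
and obtained from this some nodal information for that model. We show that the same number governs the full problem.

\begin{main-theorem}
Let $T\ge T_*$ and $0<c<1$.
\begin{itemize}
\item[(i)] Up to translation, \eqref{e:euler} has at most one solitary wave. It is symmetric about a vertical line. Along the surface, away from that line, the height increases strictly and the speed $|\nabla\psi|$ decreases strictly, with $c^2\le y<1<|\nabla\psi|$. The linearised operator \eqref{e:L} has exactly one negative eigenvalue, and its kernel is generated by translation.
\item[(ii)] If $2T\ge(1-c^2)^2$, there is exactly one solitary wave. It is a graph and depends analytically on $(T,c)$. This covers all $c<1$ when $T\ge\frac12$, and all $c^2\in[\frac1{10},1)$ when $T\ge T_*$.
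\end{itemize}
The constant $T_*$ cannot be lowered:
\begin{itemize}
\item[(iii)] There is $T_0<T_*$ such that for $T_0<T<T_*$ and $c^2=\frac8{\pi^2}$ there are infinitely many solitary waves, no two of them translates.
\end{itemize}
\end{main-theorem}

The main idea is to take as unknown the logarithm $\tau$ of the surface speed, as a function of the velocity potential. In Section~\ref{s:kernel} we compute the linearisation in this variable. It is a jump operator whose kernel is a capillary term minus a gravitational term. When $T\ge T_*$ the first dominates the second at \emph{every} $\tau\ge0$, however large. At $\tau=0$ this is a form of the observation in \cite{EJMR}.

In Section~\ref{s:sym} we prove that all subcritical solitary waves have $\tau\ge0$. This uses the flow force function of \cite{KLW} and Ahlfors' proof of the Schwarz lemma \cite{Ah}. Symmetry then follows from moving planes, in the direct form developed for nonlocal operators in \cite{CLL}; see \cite{BEP} for the gravity Whitham equation.

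Uniqueness is obtained from nondegeneracy and continuation, a plan that Frank and Lenzmann used for the fractional Laplacian \cite{FL}. Their oscillation theory is not available here. In Section~\ref{s:nondeg} we bound the Morse index from above with a singular solution of the comparison problem, and from below with a dilation. Section~\ref{s:unique} continues each wave to $c=1$, where the local theory of \cite{AK,Ki} applies. In Section~\ref{s:sharp} we glue two waves together to prove (iii), by the saddle-focus mechanism of \cite{De,BGT}. Section~\ref{s:disc} says what remains open, and Appendix~\ref{app} contains two elementary inequalities.

\section{Properties of the linearised kernel}\label{s:kernel}

Unless stated otherwise, $T\ge T_*$ and $0<c<1$. We write $R=1+\frac{c^2}2$.

\subsection{The equation for the surface speed}
The complex potential $w=\phi+i\psi$ maps $\Omega$ conformally onto $\Sigma=\R\times(0,1)$. Let $z=x+iy$ be its inverse, and put
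\[
z'=e^{g},\qquad g=-\tau+i\theta,\qquad q=e^\tau .
\]
Thus $q$ is the speed and $\theta$ the angle of the flow. A prime denotes $\partial_\phi$. A function of $\phi$ alone is a trace on the surface $\psi=1$, where $\kappa=q\theta'$, and we write $\eta=y-1$ there. With $\lambda_n=(n+\frac12)\pi$, define
\[
\omega(w)=\frac1{2\cosh(\pi w/2)},\qquad H(s)=\frac1{2\sinh(\pi s/2)},
\]
so that $\omega(s+i)=-iH(s)$. For $s>0$,
\[
H=\sum_{n\ge0}e^{-\lambda_ns},\quad J:=-H'=\sum_{n\ge0}\lambda_ne^{-\lambda_ns},\quad G:=\int_s^\infty H=\sum_{n\ge0}\frac{e^{-\lambda_ns}}{\lambda_n}.
\]
We extend $J$ and $G$ evenly. The Fourier transform of $G$ is $\tanh\xi/\xi$.

Since $g$ is real on the bed, the trace of $\tau$ determines the flow:
\begin{equation}\label{e:g}
g(w)=-\int_\R\omega(w-t)\tau(t)\dd t,\qquad y(\phi)=\int_0^1\Re z'(\phi+i\psi)\dd\psi .
\end{equation}
On the surface $\theta'=\Lambda_0\tau$, where $\Lambda_0$ has symbol $\xi\tanh\xi$, that is,
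\[
\Lambda_0v(\phi)=\mathrm{p.v.}\!\int_\R J(\phi-t)\bigl(v(\phi)-v(t)\bigr)\dd t .
\]
We use these formulas, with $z(0)=0$, for any $\tau$ in the H\"older space $C^{3/2}(\R)$. Bernoulli's condition becomes
\begin{equation}\label{e:F}
\F(\tau):=Tq\,\Lambda_0\tau-y-\tfrac{c^2}2q^2+R=0 .
\end{equation}
Let $X^s$ consist of the functions in $C^s(\R)$ whose norm on $[\phi,\phi+1]$ tends to zero as $|\phi|\to\infty$. The map $\F$ is real-analytic $C^{3/2}\to C^{1/2}$ and $X^{3/2}\to X^{1/2}$.

Equation \eqref{e:F} prescribes the Neumann data $\tau_\psi=\Lambda_0\tau$ of a harmonic function. Elliptic estimates therefore bound all derivatives of a zero of $\F$ in terms of $\|\tau\|_\infty$, and they tend to zero at infinity if $\tau$ does. \emph{By a solution we mean a nonzero $\tau\in X^{3/2}$ satisfying \eqref{e:F}.} Solitary waves are the solutions for which $z$ is injective on $\overline\Sigma$. This holds if $|\theta|<\frac\pi2$, and the surface is then a graph.

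For $\tau\in X^{3/2}$ put
\[
\Phi(\phi)=\int_0^1\Re\Bigl(z'+\frac1{z'}-2\Bigr)\dd\psi,\qquad \E=\eta^2-2T(1-\cos\theta)-c^2\Phi .
\]
The Cauchy--Riemann equations give
\begin{equation}\label{e:force}
\Phi'=(1-q^2)y',\qquad \E'=-2\F(\tau)\,y' .
\end{equation}
Solutions thus satisfy $\E\equiv0$, which is the conservation of flow force.

\subsection{Positivity and reflection}
By \eqref{e:g}, a variation $v$ of $\tau$ changes $y(\phi)$ by $-\int Y_\tau(\phi,t)v(t)\dd t$, where
\begin{equation}\label{e:Y}
Y_\tau(\phi,t)=\Im\int_\phi^{\phi+i}z'(w)\,\omega(w-t)\dd w .
\end{equation}
The integrand is real on the bed. Pushing the contour to infinity, away from the pole at $t+i$, we obtain
\begin{equation}\label{e:Y2}
Y_\tau(\phi,t)=\begin{cases}\int_\phi^\infty x'(s)H(s-t)\dd s,&t<\phi,\\[3pt] \int_{-\infty}^\phi x'(s)H(t-s)\dd s,&t>\phi.\end{cases}
\end{equation}
Since $\int Y_\tau(\phi,t)\dd t=y(\phi)$, the derivative of $\F$ is
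\begin{equation}\label{e:lin}
\F'(\tau)v(\phi)=\mathrm{p.v.}\!\int_\R K_\tau(\phi,t)\bigl(v(\phi)-v(t)\bigr)\dd t+V_\tau(\phi)v(\phi),
\end{equation}
with
\[
K_\tau(\phi,t)=Tq(\phi)J(\phi-t)-Y_\tau(\phi,t),\qquad V_\tau=T\kappa+y-c^2q^2 .
\]
At $\tau=0$ the kernel is $K_0(|\phi-t|)$, where
\[
K_0(s)=TJ(s)-G(s)=\sum_{n\ge0}\bigl(T\lambda_n-\lambda_n^{-1}\bigr)e^{-\lambda_ns}.
\]
The coefficients are non-negative exactly when $T\ge T_*$. So $K_0$ is positive and strictly decreasing, and it is not integrable at the origin.

Let $L[\tau_0,\tau_1]$ be the mean of $\F'$ over the segment from $\tau_0$ to $\tau_1$. It has the form \eqref{e:lin}, with averaged coefficients $\bar K$ and $\bar V$, and it maps $\tau_1-\tau_0$ to $\F(\tau_1)-\F(\tau_0)$.

\begin{lemma}\label{l:pos}
Let $\tau_0,\tau_1\ge0$.
\begin{itemize}
\item[(i)] $|Y_{\tau_0}(\phi,t)|\le G(\phi-t)$, and $\bar K(\phi,t)\ge K_0(|\phi-t|)>0$.
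\item[(ii)] If $\tau_1(\phi)=\tau_0(2\lambda-\phi)$, then $\bar K(\phi,t)>\bar K(\phi,2\lambda-t)$ for all distinct $\phi,t>\lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
Along the segment $q\ge1$, so $|x'|=|\cos\theta|/q\le1$. Part (i) follows from \eqref{e:Y2}.

For (ii) take $\lambda=0$. The mean $a$ of $x'$ over the segment is even, and $|a|\le1$. By \eqref{e:Y2},
\[
\bar Y(\phi,t)-\bar Y(\phi,-t)=\begin{cases}\int_\phi^\infty a(s)\bigl(H(s-t)-H(s+t)\bigr)\dd s,&t<\phi,\\[3pt] \int_{-\phi}^{\phi}a(s)H(t+s)\dd s,&t>\phi.\end{cases}
\]
In both cases this is at most $G(\phi-t)-G(\phi+t)$. Hence $\bar K(\phi,t)-\bar K(\phi,-t)\ge K_0(|\phi-t|)-K_0(\phi+t)>0$.
\end{proof}

\subsection{Fredholm properties and decay}

\begin{lemma}\label{l:fred}
For $\tau\in X^{3/2}$, the operator $\F'(\tau)\colon X^{3/2}\to X^{1/2}$ is Fredholm of index zero, and $\F'(0)$ is invertible. If $\tau\ge0$ is a solution, then $\tau$ and all elements of $\ker\F'(\tau)$ decay exponentially, with all their derivatives.
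\end{lemma}

\begin{proof}
The operator $A=\F'(0)$ has the elliptic symbol $m_T^2-c^2\ge1-c^2$. It is therefore invertible $C^{3/2}\to C^{1/2}$ and $X^{3/2}\to X^{1/2}$. Moreover,
\begin{equation}\label{e:AC}
q^{-1}\F'(\tau)=A+C_\tau ,
\end{equation}
where $C_\tau$ is of order zero with coefficients that vanish at infinity. So $C_\tau$ is compact $C^{3/2}\to X^{1/2}$. This part of the lemma only needs $T\ge\frac13$.

For the decay, let $Lv=0$, where either $L=L[0,\tau]$ and $v=\tau$, or $L=\F'(\tau)$ and $v$ is in the kernel. In both cases $\bar K>0$, and $\bar V\ge\frac12(1-c^2)$ outside some interval $[-M,M]$. Let $\rho=\operatorname{sech}(\delta\phi)$. The integral term of $L\rho$ is $O(\delta)\rho$, so $L\rho>0$ outside $[-M,M]$ if $\delta$ is small. Choose $C$ with $C\rho\ge|v|$ on $[-M,M]$. At a negative minimum of $C\rho\pm v$ we would have $L(C\rho\pm v)<0$, which is impossible. Thus $|v|\le C\rho$. The derivatives are handled by elliptic regularity and interpolation.
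\end{proof}

\section{Depression and symmetry}\label{s:sym}

\subsection{A priori bounds}
The first lemma holds for all $T$ and $c$.

\begin{lemma}\label{l:trough}
If the surface of a solitary wave has minimal height $d<1$, then $d>c^2$.
\end{lemma}

\begin{proof}
Let $(0,d)$ be a lowest point. The strip $0<y<d$ lies in $\Omega$, so $\cos\theta=1$ at this point, and $\E=0$ reads $(1-d)^2=c^2\Phi$. Now $\Phi=\Im\int(\mathrm dw/\mathrm dz-1)^2\dd z$ along any path from the bed, and we choose the vertical one. With $U=y/d-\psi$, which vanishes at both ends of the path,
\[
\Phi=\int_0^d\bigl((\psi_y-1)^2-\psi_x^2\bigr)\dd y=\frac{(1-d)^2}d+\int_0^d\bigl(U_y^2-U_x^2\bigr)\dd y .
\]
It remains to show that the last integral is positive.

In the strip, $U$ is the Poisson integral of $\rho=U(\cdot,d)\ge0$. This function is $O(x^2)$ at the origin and positive for large $|x|$. Let $U_\pm$ be the contributions from $\pm x>0$. For $\pm x\le0$,
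\[
U_\pm=\sum_{n\ge1}(-1)^{n+1}a_n^\pm e^{\pm n\pi x/d}\sin\frac{n\pi y}d,\qquad a_n^\pm=\frac1d\int_0^\infty e^{-n\pi t/d}\rho(\pm t)\dd t ,
\]
where $0<a_n^\pm=O(n^{-3})$. By Parseval's formula the integral equals $\frac{2\pi^2}d\sum n^2a_n^+a_n^->0$.
\end{proof}

\begin{lemma}\label{l:min}
If a solution has $q_0:=\min q<1$, then $y\le\frac1{1+q_0}+\frac{c^2}2$ at any point where $q=q_0$.
\end{lemma}

\begin{proof}
Let $\phi_0$ be such a point and $v=\tau-\log q_0\ge0$. The height function of $v$ is $q_0y$, and that of $0$ is $1$. Apply Lemma~\ref{l:pos}(i) along the segment from $0$ to $v$. Since $v(\phi_0)=0$, we get at $\phi_0$
\[
q_0y-1\ge-\int G(\phi_0-t)v(t)\dd t\ge-T\int J(\phi_0-t)v(t)\dd t=\frac{T\kappa}{q_0}.
\]
Now insert $T\kappa=y-1-\frac{c^2}2(1-q_0^2)$.
\end{proof}

\begin{theorem}\label{t:positive}
Every solitary wave satisfies $\tau\ge0$ and $|\theta|<\pi$.
\end{theorem}

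\begin{proof}
By Lemma~\ref{l:trough}, $y\ge c^2$ on the surface. Let $\gamma=\inf qy>0$, taken over the surface, and
\[
P(t)=Rt-\frac{t^2}2+\frac{c^2\gamma^2}{2t}.
\]
Then $T\kappa+P'(y)=\frac{c^2}2(q^2-\gamma^2/y^2)\ge0$, and
\[
\bigl(T\cos\theta-P(y)\bigr)'=-\bigl(T\kappa+P'(y)\bigr)y' .
\]
Start at a point with $0<|\theta|\le\pi$. Move to the right if $\theta>0$ and to the left if $\theta<0$, until $\theta$ vanishes or infinity is reached. Suppose that $|\theta|<\pi$ on the way. Then $y$ increases to a final height $y_1$, and at the starting point
\begin{equation}\label{e:arc}
T(1-\cos\theta)\le P(y_1)-P(y).
\end{equation}
As $P'(t)\le R-t$, the right-hand side is at most $\frac12(R-c^2)^2<2T$. We may start at the last point where $\theta=\pi$, or at the first where $\theta=-\pi$, so there are no such points. Hence $|\theta|<\pi$, and \eqref{e:arc} applies wherever $\theta\ne0$.

Suppose now that $\min q<1$. Lemma~\ref{l:min} gives $\gamma<\frac12(1+c^2)<1$, so $\gamma$ is attained at some $\phi_1$. Define $\alpha\in(0,\pi)$ by $\sin\alpha=\gamma\alpha$, and consider in $\Sigma$
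\[
W=\log\frac{\alpha\,q\,y}{\sin\alpha\psi},\qquad \Delta W=\frac{\alpha^2}{\sin^2\alpha\psi}\bigl(1-e^{-2W}\bigr).
\]
The equation follows from $\Delta\tau=\Delta y=0$ and $|\nabla y|=1/q$. The function $W$ vanishes on the bed, and is non-negative on the surface and at infinity. It cannot have a negative interior minimum, so $W\ge0$. Since $W$ vanishes at $\phi_1+i$, we have $W_\psi\le0$ there. Multiplied by $qy=\gamma$, this says that
\begin{equation}\label{e:hopf}
\kappa y+\cos\theta\le\cos\alpha\qquad\text{at }\phi_1 .
\end{equation}

We claim that \eqref{e:arc} holds at $\phi_1$ with some $y_1\ge1$. If $\theta(\phi_1)=0$, then $\kappa<0$ by \eqref{e:hopf}, and we first take $y_1=y(\phi_1)$. In every case, either $y_1=1$, or $y_1$ is the height of a point with $\kappa\le0$, so that $P'(y_1)\ge0$. Since $P'$ is concave and $P'(1)>0$, a value $y_1<1$ satisfies $P(y_1)\le P(1)$ and may be replaced by $1$.

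At $\phi_1$ we also have $T\kappa=-P'(y)$. Hence \eqref{e:arc} and \eqref{e:hopf} yield
\[
T(1-\cos\alpha)\le P(y_1)-P(y)+yP'(y)=P(y_1)-\frac{y^2}2-\frac{c^2\gamma^2}y .
\]
This contradicts Lemma~\ref{l:A1}.
\end{proof}

\subsection{Moving planes}

\begin{theorem}\label{t:sym}
A solution $\tau\ge0$ is positive. After a translation it is even, with $\tau'<0$ on $(0,\infty)$.
\end{theorem}

\begin{proof}
At a zero of $\tau$, Lemma~\ref{l:pos}(i) would give $L[0,\tau]\tau<0$. So $\tau>0$.

Let $\tau^\lambda=\tau(2\lambda-\cdot)$, $v_\lambda=\tau^\lambda-\tau$ and $L=L[\tau,\tau^\lambda]$, so that $Lv_\lambda=0$. For any $v$ that is odd about $\lambda$, and $\phi>\lambda$,
\begin{equation}\label{e:odd}
\begin{aligned}
Lv(\phi)={}&\mathrm{p.v.}\!\int_\lambda^\infty\bigl(\bar K(\phi,t)-\bar K(\phi,2\lambda-t)\bigr)\bigl(v(\phi)-v(t)\bigr)\dd t\\
&+\Bigl(\bar V(\phi)+2\int_{-\infty}^\lambda\bar K(\phi,t)\dd t\Bigr)v(\phi).
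\end{aligned}
\end{equation}
By Lemma~\ref{l:pos}(ii), if $Lv=0$ and $v\ge0$ on $(\lambda,\infty)$, then $v$ is either positive there or identically zero.

Suppose that $v_\lambda$ has a negative minimum over $(\lambda,\infty)$, at $\phi_*$. Then \eqref{e:odd} and Lemma~\ref{l:pos} give
\[
\bar V(\phi_*)+2\int_{\phi_*-\lambda}^\infty K_0(s)\dd s\le0 .
\]
As $\bar V$ is uniformly bounded, $\phi_*-\lambda\ge\delta$ for some fixed $\delta>0$. Also, $\bar V(\phi)$ is close to $1-c^2$ when both $|\phi|$ and $|2\lambda-\phi|$ are large. So one of $\phi_*$ and $2\lambda-\phi_*$ lies in a fixed compact set. Since $\tau(\phi_*)>\tau(2\lambda-\phi_*)$, and $\tau$ is positive and decays, $\phi_*$ itself does. Thus
\begin{equation}\label{e:where}
\lambda+\delta\le\phi_*\le M,
\end{equation}
with $\delta$ and $M$ independent of $\lambda$.

It follows that $v_\lambda\ge0$ on $(\lambda,\infty)$ for all $\lambda\ge M$. Let $[\lambda_0,\infty)$ be the largest interval of such $\lambda$. On it $\tau$ is non-increasing, so $\lambda_0$ is finite. There are $\lambda_n\uparrow\lambda_0$ for which $v_{\lambda_n}$ has a negative minimum. By \eqref{e:where}, $v_{\lambda_0}$ vanishes somewhere in $(\lambda_0,\infty)$, and hence identically. Finally, the odd function $-\tau'$ lies in the kernel of $\F'(\tau)$, and is non-negative and therefore positive on $(\lambda_0,\infty)$.
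\end{proof}

Let $\Sol(T,c)$ be the set of even solutions with $\tau\ge0$ and $|\theta|<\pi$. We do not require $z$ to be injective. By Theorems~\ref{t:positive} and~\ref{t:sym}, \emph{every solitary wave has a translate in $\Sol(T,c)$}. We write $\Sigma_+=(0,\infty)\times(0,1)$.

\begin{corollary}\label{c:shape}
If $\tau\in\Sol(T,c)$, then $0<\theta<\pi$ in $\Sigma_+$. On the surface, for $\phi>0$,
\[
y'>0,\qquad c^2\le y<1,\qquad 2T(1-\cos\theta)<\eta^2\le(1-c^2)^2 .
\]
In particular $\cos\theta>-\frac14$.
\end{corollary}

\begin{proof}
By the maximum principle $\theta_\psi=-\tau_\phi>0$ in $\Sigma_+$. So $\theta>0$, $y'>0$ and $y<1$. On the axis $\phi=0$ the function $z'$ is positive, with mean $y(0)$. Jensen's inequality gives $\eta(0)^2=c^2\Phi(0)\ge c^2\eta(0)^2/y(0)$, that is, $y(0)\ge c^2$. By \eqref{e:force}, $\Phi$ decreases to zero, so $\Phi>0$. With $\E=0$ this is the bound on $\theta$. Lastly, $1-\frac{\pi^2}8>-\frac14$.
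\end{proof}

\section{Nondegeneracy}\label{s:nondeg}

Fix $\tau\in\Sol(T,c)$. The linearisation becomes symmetric when written in terms of the normal displacement of the surface; compare \cite{Pl}. Let $\dot z$ be a holomorphic variation of $z$, and put $F=\Im(\dot z/z')$. Let $\dot z/z'=r+if$ on the surface, so that $r'=F_\psi$. From $\dot g=\dot z'/z'$ we find
\begin{gather*}
\dot y=y'r+x'f,\qquad\dot\tau=\tau'r-F_\psi+\theta'f,\\
\dot\kappa=\kappa'r+q\bigl((f'-\tau'f)'+\theta'^2f\bigr).
\end{gather*}
The terms containing $r$ cancel in the linearised Bernoulli condition, leaving the pointwise identity
\begin{equation}\label{e:var}
q^{-2}\bigl(\dot y+c^2q^2\dot\tau-T\dot\kappa\bigr)=-T(q^{-1}f')'+\mathcal Vf-c^2F_\psi=:\Lop[F].
\end{equation}
Here $\mathcal V=q^{-2}x'+c^2\theta'+Tq^{-1}(\tau''-\theta'^2)$, which tends to $1$ at infinity. If $F$ is bounded and vanishes on the bed, then $F_\psi=\Lambda f$, where $\Lambda$ has symbol $\xi\coth\xi$. We therefore define
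\begin{equation}\label{e:L}
\Lop f=-T(q^{-1}f')'+\mathcal Vf-c^2\Lambda f .
\end{equation}
This operator is self-adjoint in $L^2(\R)$ and preserves parity. Let $Q$ be its quadratic form on $H^1(\R)$. Recall that $\langle f,\Lambda f\rangle$ is the least Dirichlet integral among extensions of $f$ to $\Sigma$ that vanish on the bed.

The translation $\dot z=-1$ gives $F_0=q\sin\theta$, which is positive in $\Sigma_+$. Its trace $f_0$ is odd and satisfies $\Lop f_0=0$.

\subsection{Odd perturbations}

\begin{lemma}\label{l:oddform}
If $f\in H^1(\R)$ is odd, then $Q(f)\ge0$, with equality only for multiples of $f_0$.
\end{lemma}

\begin{proof}
We use the variation in $\Sigma_+$ produced by a point source of $\tau$ at the trough,
\[
\dot z(w)=-\int_w^{+\infty}z'\omega\dd w,\qquad F_1=\Im(\dot z/z').
\]
The function $F_1$ vanishes on the bed and decays exponentially. On the surface $\dot\tau=0$, $\dot\theta=-H$ and $\dot y=I$, where $I(\phi)=Y_\tau(\phi,0)=\int_\phi^\infty x'H$. By \eqref{e:var},
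\begin{equation}\label{e:F1}
\Lop[F_1]=-q^{-2}K_\tau(\phi,0)<0\qquad(\phi>0).
\end{equation}
The quotient $h_1=F_1/F_0$ is smooth up to the bed, by Hopf's lemma. We need two facts about it.

\emph{First, $h_1\to+\infty$ uniformly as $\phi\to0$.} On the axis, $F_1=\frac1{z'}\int_0^\psi z'\omega\dd\psi$, where $z'$ and $\omega$ are positive. Near $w=i$ we have $F_1=-\frac1\pi\log|w-i|+O(1)$. Hence $F_1\gtrsim\psi$ near the axis, whereas $0<F_0\lesssim\phi\psi$.

\emph{Second, $h_1'<0$ on the surface.} There $h_1=I\cot\theta+\int_\phi^\infty y'H$. Differentiation gives
\[
h_1'=-\frac{B}{q\sin^2\theta},\qquad B=H\sin\theta+\kappa I,\qquad B'=\kappa'I-J\sin\theta .
\]
The bounded harmonic function $\arg(z'\omega)$ vanishes on the bed and the axis, and equals $\theta-\frac\pi2$ on the surface. Hence $\Re(z'\omega)>0$ in $\Sigma_+$, and $I>0$ by \eqref{e:Y}. Furthermore $I\le G<TJ$, and $T\kappa'=y'+c^2q^2\tau'\le\sin\theta$. So $B'<0$. Since $B$ vanishes at infinity, $B>0$.

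Now let $f$ be odd, with restriction in $C_c^\infty(0,\infty)$, and put $h=f/f_0$. By the second fact, $h=\chi(h_1)$ on the surface for some $\chi\in C_c^\infty(\R)$. Let $\Gamma(s)=\int_s^\infty\chi'^2$. By the first fact, $\chi(h_1)$ and $\Gamma(h_1)$ vanish near the axis. Using $F_0\chi(h_1)$ as an extension of $f$, and $\Lop f_0=0$, we obtain
\[
\tfrac12Q(f)\ge T\int_0^\infty q^{-1}f_0^2h'^2\dd\phi-c^2\iint_{\Sigma_+}F_0^2|\nabla\chi(h_1)|^2 .
\]
Here $h'^2=-h_1'\,\Gamma(h_1)'$ and $|\nabla\chi(h_1)|^2=-\nabla h_1\cdot\nabla\Gamma(h_1)$. The field $F_0^2\nabla h_1=F_0\nabla F_1-F_1\nabla F_0$ is divergence free, vanishes on the bed and decays exponentially. Integration by parts turns the right-hand side into
\[
-\int_0^\infty\Gamma(h_1)\bigl(f_0\Lop[F_1]-F_1\Lop f_0\bigr)\dd\phi=\int_0^\infty\Gamma(h_1)\,f_0\,q^{-2}K_\tau(\phi,0)\dd\phi .
\]
Since $\Gamma(h_1(\phi))=\int_0^\phi h'^2/|h_1'|$, this proves
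\[
\tfrac12Q(f)\ge\int_0^\infty\varrho\,\bigl((f/f_0)'\bigr)^2\dd\phi,\qquad\varrho(\phi)=\frac1{|h_1'(\phi)|}\int_\phi^\infty\frac{f_0K_\tau(t,0)}{q^2}\dd t>0 .
\]
By density and Fatou's lemma, the inequality extends to all odd $f\in H^1$.
\end{proof}

\subsection{Even perturbations}

\begin{lemma}\label{l:even}
If $f\in H^1(\R)$ is even and nonzero, and $f(0)=0$, then $Q(f)>0$.
\end{lemma}

\begin{proof}
Let $\tilde f=\operatorname{sgn}(\phi)f\in H^1$. The local terms of $Q(f)$ and $Q(\tilde f)$ agree. Both $\langle f,\Lambda f\rangle$ and $\langle\tilde f,\Lambda\tilde f\rangle$ are twice a least Dirichlet integral over $\Sigma_+$, but only in the second must the extension vanish on the axis. If they were equal, the minimiser would have zero Cauchy data on the axis, and $f$ would vanish. As $\Lambda$ enters $Q$ with a minus sign, $Q(f)>Q(\tilde f)\ge0$.
\end{proof}

\begin{lemma}\label{l:neg}
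There is an even $f_2\in H^1(\R)$ with $Q(f_2)<0$.
\end{lemma}

\begin{proof}
Take the dilation $\dot z=z-i$, with $F_2=\Im((z-i)/z')$ and trace $f_2$. This trace is even, and decays exponentially by Lemma~\ref{l:fred}. Here $\dot y=\eta$, $\dot\tau=-1$ and $\dot\kappa=-\kappa$. Let $U\ge0$ be the bounded harmonic function that equals $q-1$ on the bed and $0$ on the surface. Let $E=F_2+1-\psi$, which decays and equals $-U$ on the bed. Then $E+U$ is the extension of $f_2$ that defines $\Lambda f_2$. By \eqref{e:var} and \eqref{e:F},
\[
\Lop f_2=q^{-2}(\eta+T\kappa)-c^2U_\psi=q^{-2}\bigl(2T\kappa-\tfrac{c^2}2(q^2-1)\bigr)-c^2U_\psi .
\]
Put $\mathrm d\sigma=q^{-2}f_2\dd\phi=\eta\dd x-x\dd y$ on the surface, and $\mathcal C=\int_{\psi=0}U^2\dd x$. We claim that
\begin{align*}
\int\kappa\dd\sigma&=-\int(1-\cos\theta)q^{-1}\dd\phi,\\
\int(q^2-1)\dd\sigma&=-\mathcal C-2\langle\eta,\Lambda\eta\rangle,\\
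\int f_2U_\psi\dd\phi&=\tfrac12\mathcal C+\iint_\Sigma|\nabla U|^2 .
\end{align*}
For the first, integrate $\kappa\dd\sigma=\eta\dd(\sin\theta)+x\dd(\cos\theta-1)$ by parts. For the second, note that $\mathrm d\sigma=\Im((z-i)\dd\bar z)$ and
\[
(q^2-1)\dd\bar z=\Bigl(\frac{(1-z')^2}{z'}-2\Lambda\eta\Bigr)\dd\phi ,
\]
because $x'=1+\Lambda\eta$. Then move the holomorphic term to the bed. The third is Green's formula for $E$ and $U$, with $E_\psi=xU'$ on the bed. Altogether,
\[
Q(f_2)=c^2\langle\eta,\Lambda\eta\rangle-2T\int(1-\cos\theta)q^{-1}\dd\phi-c^2\iint_\Sigma|\nabla U|^2 .
\]

Since $q\ge1$, we have $2(1-\cos\theta)/q\ge\eta'^2$. The function $U/(1+U)$ has a smaller Dirichlet integral than $U$, and vanishes on the surface. On the bed it equals $1-z'$, whose Fourier transform is $-\hat\eta\,\xi/\sinh\xi$. Therefore
\[
Q(f_2)\le\frac1{2\pi}\int_\R\Bigl[c^2\xi\coth\xi\Bigl(1-\frac{\xi^2}{\sinh^2\xi}\Bigr)-T\xi^2\Bigr]|\hat\eta|^2\dd\xi .
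\]
This is negative by Lemma~\ref{l:A2}, because $T>\frac25$.
\end{proof}

\begin{theorem}\label{t:nondeg}
The operator $\Lop$ has exactly one negative eigenvalue, and its kernel is spanned by $f_0$. The kernel of $\F'(\tau)$ in $X^{3/2}$ is spanned by $\tau'$. In particular, $\F'(\tau)$ is invertible on even functions.
\end{theorem}

\begin{proof}
Any two-dimensional space of even functions contains a nonzero $f$ with $f(0)=0$. By Lemma~\ref{l:even}, the even spectral subspace of $\Lop$ for $(-\infty,0]$ thus has dimension at most one. By Lemma~\ref{l:neg} it belongs to a negative eigenvalue. Lemma~\ref{l:oddform} deals with odd functions.

Let $\F'(\tau)v=0$, and let $\dot z$ be the variation generated by $v$. It is bounded and real on the bed. By Lemma~\ref{l:fred} and \eqref{e:var}, $f$ decays exponentially and $\Lop f=0$. So $f=af_0$ for some real $a$. Then $(\dot z+a)/z'$ is bounded and real on $\partial\Sigma$, hence a real constant $b$. This gives $\dot g=bg'$ and $v=b\tau'$. The last claim follows from Lemma~\ref{l:fred}.
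\end{proof}

\section{Global continuation and uniqueness}\label{s:unique}

\subsection{Compactness}

\begin{lemma}\label{l:bound}
Every $\tau\in\Sol(T,c)$ satisfies $q\le c^{-2}e^{6/T}$.
\end{lemma}

\begin{proof}
Let $u=q\cos\theta=\Re(1/z')$. We use the identities
\[
\int_0^1u(0,\psi)\dd\psi=2\int_0^\infty Gu\dd\phi,\qquad\tau(0,1)-\tau(0,0)=\int_0^\infty\frac{2\theta(\phi)}{\sinh\pi\phi}\dd\phi .
\]
Both are checked on Fourier modes, using $u_\psi=\theta=0$ on the bed. The left-hand side of the first equals $\Phi(0)+2-y(0)\le c^{-2}+2$.

Multiplying \eqref{e:F} by $x'$ gives $T(\sin\theta)'=(y-R)x'+\frac{c^2}2u$. Integrate this against $G$ over $(0,\infty)$, where $G$ has integral $\frac12$:
\[
T\int_0^\infty H\sin\theta\dd\phi\le\tfrac R2+\tfrac{c^2}4(c^{-2}+2)\le\tfrac32 .
\]
Corollary~\ref{c:shape} implies $\theta\le2\sin\theta$, and $1/\sinh\pi\phi\le H(\phi)$. Hence $\tau(0,1)-\tau(0,0)\le6/T$. Finally, $y\ge c^2\psi$ in $\Sigma$ by the maximum principle, so $q\le c^{-2}$ on the bed.
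\end{proof}

As in \cite{CWW}, compactness at infinity follows from the absence of bores.

\begin{lemma}\label{l:compact}
Let $\tau_n\in\Sol(T,c_n)$ with $c_n\to c\in(0,1]$. Then a subsequence converges in every $X^s$. The limit lies in $\Sol(T,c)$ if $c<1$, and is zero if $c=1$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:bound}, a subsequence converges locally, with all derivatives, to an even $\tau\ge0$. This function is non-increasing on $(0,\infty)$ and satisfies $\F(\tau)=0$ and $\E=0$. As $\phi\to\infty$ the flow tends to a uniform one, of depth $d=e^{-\tau(\infty)}\le1$. The two equations become
\[
d+\frac{c^2}{2d^2}=1+\frac{c^2}2,\qquad(1-d)^2=\frac{c^2(1-d)^2}d .
\]
If $d<1$, the second gives $d=c^2$, and then the first gives $c=1$, a contradiction. So $\tau$ decays. By monotonicity the convergence is uniform, and by interpolation it holds in every $X^s$.

If $c<1$, the limit is nonzero because $\F'(0)$ is invertible. It satisfies $|\theta|<\pi$ by Corollary~\ref{c:shape}. If $c=1$, the same corollary gives $\eta=0$, whence $\tau=0$.
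\end{proof}

\subsection{Counting the solutions}
We quote the local theory, which comes from a reduction to a two-dimensional centre manifold.

\begin{theorem}[\cite{AK,Ki}]\label{t:local}
For each $T>\frac13$ there is a neighbourhood of the uniform flow, in a norm controlling finitely many derivatives, with the following property. For every $c<1$ close enough to $1$, it contains exactly one solitary wave up to translation.
\end{theorem}

\begin{theorem}\label{t:unique}
For all $T\ge T_*$ and $0<c<1$, the set $\Sol(T,c)$ has exactly one element. It depends analytically on $(T,c)$.
\end{theorem}

\begin{proof}
Let $\tau\in\Sol(T,c)$. By Theorem~\ref{t:nondeg} and the implicit function theorem, there is a locally unique even solution $\tilde\tau$ for nearby parameters, and it is analytic in them. Clearly $|\tilde\theta|<\pi$.

We check that $\tilde\tau\ge0$ as long as the Bond number remains at least $T_*$. Otherwise $\min\tilde q$ is slightly less than $1$. By Lemma~\ref{l:min} it is attained at a point where $\tilde y$ is bounded away from $1$. Such points lie in a fixed compact set, on which $\tau$ has a positive lower bound. This is impossible for $\tilde\tau$ close to $\tau$.

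Together with Lemma~\ref{l:compact}, this shows that for fixed $T$ the number of elements of $\Sol(T,c)$ is finite and locally constant in $c\in(0,1)$. For $c$ near $1$ all elements are small solitary waves, again by Lemma~\ref{l:compact}. By Theorem~\ref{t:local} there is then at most one. There is at least one, since the wave in Theorem~\ref{t:local} has a translate in $\Sol(T,c)$.
\end{proof}

\begin{proof}[Proof of the Main Theorem, {\rm(i)} and {\rm(ii)}]
Every solitary wave is a translate of the element of $\Sol(T,c)$. Its properties are given by Theorem~\ref{t:sym}, Corollary~\ref{c:shape} and Theorem~\ref{t:nondeg}. If $2T\ge(1-c^2)^2$, Corollary~\ref{c:shape} gives $|\theta|<\frac\pi2$, so this element is a solitary wave and a graph. Note that $2T_*>0.81$.
\end{proof}

\section{Non-uniqueness below the threshold}\label{s:sharp}

We now prove (iii). Fix $c^2=\frac8{\pi^2}$, and let $\tau_*$ be the element of $\Sol(T_*,c)$. It satisfies $|\theta|<\frac\pi2$.

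\subsection{Oscillatory tails}
The decay rates of the linear problem are the zeros of
\[
\Delta_T(\nu)=1-T\nu^2-c^2\nu\cot\nu=\nu\cot\nu\,\bigl(m_T(i\nu)^2-c^2\bigr).
\]
We have
\[
m_T(i\nu)^2=1-2\sum_{n\ge0}\bigl(T-\lambda_n^{-2}\bigr)\frac{\nu^2}{\lambda_n^2-\nu^2}.
\]
At $T=T_*$ the first term of the sum disappears. The function is then real only for real $\nu^2$, decreases strictly for $\nu^2<\lambda_1^2$, and equals $c^2$ at $\nu=\frac\pi2$. So in $|\Re\nu|<\pi$ the only zeros of $\Delta_{T_*}$ are double zeros at $\pm\frac\pi2$, and $\Delta_{T_*}\ge0$ at nearby real points.

Since $\Delta_T=\Delta_{T_*}+(T_*-T)\nu^2$, Rouch\'e's theorem gives the following for $T$ slightly below $T_*$. The zeros in $|\Re\nu|\le\frac{3\pi}4$ are four simple non-real numbers $\pm\nu_T,\pm\bar\nu_T$, with $\nu_T\to\frac\pi2$ as $T\to T_*$.

Let $a=\frac{2\pi}5$. At $T=T_*$, the operator $A$ of Lemma~\ref{l:fred} is invertible in the H\"older spaces with weight $\cosh(a'\phi)$, for each $a'<\frac\pi2$. As $A\tau_*$ is quadratic in $\tau_*$, the decay rate of $\tau_*$ can be doubled repeatedly until it reaches $a$. By \eqref{e:AC} and Theorem~\ref{t:nondeg}, the implicit function theorem applies in the even space with weight $\cosh(a\phi)$. It yields even solutions $\tau_T$ near $\tau_*$, continuous in $T$, which decay at rate $a$ with all derivatives.

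\begin{lemma}\label{l:tail}
For $T<T_*$ close to $T_*$ there is $A_T\ne0$ such that the wave $\tau_T$ satisfies
\[
y-\psi=\Re\bigl(A_Te^{-\nu_T\phi}\sin\nu_T\psi\bigr)+O(e^{-3\pi\phi/4})\qquad(\phi\to\infty)
\]
in $\overline\Sigma$, together with first derivatives.
\end{lemma}

\begin{proof}
Bernoulli's condition has the form $\eta-T\eta''-c^2\Lambda\eta=N_T$, where $N_T$ is quadratic in $z'-1$ and $z''$. So $\tilde N_T(\nu)=\int N_Te^{\nu\phi}\dd\phi$ is holomorphic in $|\Re\nu|<2a$, continuous in $T$, and decays rapidly along vertical lines. Moreover,
\[
y-\psi=\frac1{2\pi i}\int_{\Re\nu=0}\frac{\tilde N_T(\nu)}{\Delta_T(\nu)}\,\frac{\sin\nu\psi}{\sin\nu}\,e^{-\nu\phi}\dd\nu .
\]
Moving the contour to $\Re\nu=\frac{3\pi}4$ gives the expansion, with $A_T$ a nonzero multiple of $\tilde N_T(\nu_T)$.

Suppose that $A_T=0$ along a sequence $T\to T_*$. Then $\tilde N_T$ vanishes at both $\nu_T$ and $\bar\nu_T$, so $\tilde N_{T_*}$ has a double zero at $\frac\pi2$. It follows that $\tau_*=O(e^{-3\pi\phi/4})$ on the bed. But $\tau_*>0$, so \eqref{e:g} gives $\tau_*\gtrsim e^{-\pi|\phi|/2}$ there.
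\end{proof}

\subsection{Waves with two troughs}
By \eqref{e:force}, $\int\F(\tau)y'\dd\phi=0$ for all $\tau\in X^{3/2}$. Differentiating at $\tau_*$ shows that the range of $\F'(\tau_*)$ is annihilated by $y_*'$. Choose $p\in C_c^\infty(\R)$ with $\int py_*'\dd\phi\neq0$. By Theorem~\ref{t:nondeg} and $\tau_*'(1)\ne0$, the map
\begin{equation}\label{e:aug}
(r,\mu)\mapsto\bigl(\F'(\tau_T)r-\mu p,\ r(1)\bigr)
\end{equation}
is invertible $X^{3/2}\times\R\to X^{1/2}\times\R$ at $T=T_*$. Fix $T<T_*$ so close to $T_*$ that this invertibility, the condition $\int py_T'\dd\phi\ne0$, the bound $|\theta|<\frac\pi2$ and Lemma~\ref{l:tail} all hold.

For large $\ell$, set
\[
\tau^\ell=\tau_T(\cdot-\ell)+\tau_T(\cdot+\ell),\qquad p^\ell(\phi)=p(\phi-\ell)+p(-\phi-\ell).
\]
The residual $\F(\tau^\ell)$ is bounded by products of the two tails, so it is $O(e^{-2a\ell})$ in $X^{1/2}$.

On even functions, the index-zero operators
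\[
(r,\mu)\mapsto\bigl(\F'(\tau^\ell)r-\mu p^\ell,\ r(\ell+1)\bigr)
\]
have uniformly bounded inverses for large $\ell$. If not, there are $\ell_n\to\infty$ and unit vectors $(r_n,\mu_n)$ whose images tend to zero. Any local limit of $(r_n(\cdot+\ell_n),\mu_n)$ is a bounded null vector of \eqref{e:aug}. It decays by \eqref{e:AC}, and hence is zero. Thus $\mu_n\to0$, and $r_n\to0$ locally in $C^1$ around $\pm\ell_n$. The coefficients of $C_{\tau^{\ell_n}}$ are small away from these points, so $C_{\tau^{\ell_n}}r_n\to0$ in $X^{1/2}$. By \eqref{e:AC}, $Ar_n\to0$, a contradiction.

The contraction principle now gives an even $r$ and a number $\mu$, both continuous in $\ell$ and of size $O(e^{-2a\ell})$, with
\[
\F(\tau^\ell+r)=\mu p^\ell .
\]
It remains to make $\mu$ vanish. For $\tau^\ell+r$, the identity \eqref{e:force} gives
\begin{equation}\label{e:mu}
\E(0)=2\mu\int_0^\infty p^\ell y'\dd\phi=2\mu\Bigl(\int py_T'\dd\phi+o(1)\Bigr).
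\end{equation}

We can also compute $\E(0)$ from the tails. Write $\nu=\nu_T$ and $Z=A_Te^{-\nu\ell}$. As $g$ is linear in $\tau$, Lemma~\ref{l:tail} shows that on the axis
\[
z'-1=2\Re(Z\nu\cos\nu\psi)+o(|Z|),\qquad\eta(0)=2\Re(Z\sin\nu)+o(|Z|).
\]
Since $\theta(0)=0$, this gives $\E(0)=2\Re\bigl(Z^2\beta(\nu,\nu)\bigr)+2|Z|^2\beta(\nu,\bar\nu)+o(|Z|^2)$, where
\begin{align*}
\beta(\nu_1,\nu_2)&=\sin\nu_1\sin\nu_2-c^2\nu_1\nu_2\int_0^1\cos\nu_1\psi\,\cos\nu_2\psi\dd\psi\\
&=\sin\nu_1\sin\nu_2\,\frac{\nu_1^2\Delta_T(\nu_2)-\nu_2^2\Delta_T(\nu_1)}{\nu_1^2-\nu_2^2}.
\end{align*}
Thus $\beta(\nu,\bar\nu)=0$, while $\beta(\nu,\nu)=-\frac12\nu\Delta_T'(\nu)\sin^2\nu\ne0$. Since $\nu$ is not real, $\E(0)$ changes sign infinitely often as $\ell\to\infty$. By \eqref{e:mu}, $\mu$ vanishes along a sequence $\ell_n\to\infty$.

The corresponding solutions have $|\theta|<\frac\pi2$ and are therefore solitary waves. Their two main troughs are $2\ell_n+O(1)$ apart in $\phi$, so infinitely many of them are distinct modulo translation. This proves (iii). \qed

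\section{Discussion and summary of results}\label{s:disc}

For $T\ge\frac12$ the subcritical solitary waves form one analytic curve, parametrised by $c\in(0,1)$. There are no folds, secondary bifurcations or isolated branches, and no asymmetric or multi-troughed waves. For $T_*\le T<\frac12$ the same holds for the solutions in $\Sol(T,c)$, and they include all solitary waves.

Three questions are left open. When $2T<(1-c^2)^2$ we have not determined whether $z$ is injective; the computations in \cite{HV} indicate that the surface eventually traps a bubble. For $c\ge1$, Lemma~\ref{l:trough} shows that a solitary wave cannot dip below $y=1$, but we have not excluded waves of elevation. Finally, (iii) treats only Bond numbers just below $T_*$, although we expect non-uniqueness at suitable speeds throughout $\frac13<T<T_*$.

\appendix
\section{Two inequalities}\label{app}

\begin{lemma}\label{l:A1}
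Let $T\ge T_*$, $0<b<1$, $y\ge b$ and $y_1\ge1$. Let $\alpha\in(0,\pi)$ be such that $\gamma=\sin\alpha/\alpha<\frac12(1+b)$. Then
\[
T(1-\cos\alpha)+\frac{y^2}2+\frac{b\gamma^2}y>P(y_1):=\Bigl(1+\frac b2\Bigr)y_1-\frac{y_1^2}2+\frac{b\gamma^2}{2y_1}.
\]
\end{lemma}

\begin{proof}
Let $s=\frac\alpha2$. The classical inequality $(\sin s/s)^3>\cos s$ on $(0,\frac\pi2)$ \cite{Mit} and the inequality of the means give $(\sin s/s)^2+\tan s/s>2$. Multiplied by $\cos^2s$, this reads $\gamma^2+\gamma>1+\cos\alpha$. We may thus replace $1-\cos\alpha$ by $2-\gamma-\gamma^2$. Write $y_1=1+e$, and note that $T>0.405$.

\emph{The case $b\ge\gamma$.} Here $\frac{y^2}2+\frac{b\gamma^2}y\ge\frac{b^2}2+\gamma^2$. Minimise the resulting expression over all real $b$, and use $y_1^{-2}\le1-2e+3e^2$. The difference of the two sides is then at least
\begin{align*}
&\tfrac25(2-\gamma-\gamma^2)+\gamma^2-y_1+\tfrac12y_1^2-\tfrac18\bigl(y_1+\gamma^2/y_1\bigr)^2\\
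&\qquad\ge\tfrac7{40}-\tfrac25\gamma+\tfrac7{20}\gamma^2-\tfrac18\gamma^4+(1-\gamma^4)\bigl(\tfrac38e^2-\tfrac14e\bigr)\\
&\qquad\ge\tfrac1{60}(1-\gamma)\bigl(8(1-\gamma)^2+\gamma^2(5\gamma-3)\bigr).
\end{align*}
This is clearly positive for $\frac35\le\gamma<1$. For $\gamma\le\frac35$ it is positive because $8(1-\gamma)^2>3\gamma^2$.

\emph{The case $b\le\gamma$.} From $\gamma^2/y\ge2\gamma-y$ we get $\frac{y^2}2+\frac{b\gamma^2}y\ge2b\gamma-\frac{b^2}2$. So it suffices to show that
\[
\Psi(b)=T(2-\gamma-\gamma^2)+2b\gamma-\tfrac12b^2-P(y_1)
\]
is positive for $\max\{0,2\gamma-1\}\le b\le\gamma$. It is concave in $b$, and positive at $b=\gamma$ by the first case. If $\gamma\le\frac12$, then $\Psi(0)\ge\frac54T-\frac12>0$.

There remains $b=2\gamma-1>0$. Using $y_1^{-1}\le1-e+e^2$ and maximising over $e$,
\[
P(y_1)-\frac{1+b+b\gamma^2}2\le\frac{b^2(1-\gamma^2)^2}{8(1-b\gamma^2)}=\frac{b^2(1-b)(1+\gamma)^2}{16(1+\gamma+2\gamma^2)}\le\frac{b^2(1-b)}{14}.
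\]
The last step is $(3\gamma-1)^2\ge0$. Consequently,
\[
\frac{\Psi(b)}{1-b}\ge\Bigl(\frac{5T}4-\frac12\Bigr)+\Bigl(\frac T4-\frac18\Bigr)b+\frac{3b^2}{56}\ge\frac1{160}-\frac b{40}+\frac{3b^2}{56}>0 .\qedhere
\]
\end{proof}

\begin{lemma}\label{l:A2}
For real $\xi\ne0$ one has $\xi\coth\xi\,(1-\xi^2/\sinh^2\xi)<\frac25\xi^2$.
\end{lemma}

\begin{proof}
The difference of the two sides, multiplied by $4\sinh^3\xi/\xi$, is
\[
\tfrac25\xi(\sinh3\xi-3\sinh\xi)-\cosh3\xi+(1+4\xi^2)\cosh\xi=\sum_{n\ge2}\frac{a_n\xi^{2n}}{(2n)!},
\]
with $a_n=9^n(\frac{4n}{15}-1)+16n^2-\frac{52}5n+1$. These coefficients are positive for $n\ge4$. The first three terms are $\xi^4(\frac4{15}-\frac2{45}\xi^2+\frac{17}{1050}\xi^4)$, and the bracket has negative discriminant as a polynomial in $\xi^2$.
\end{proof}

\end{document}
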